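\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Landau damping around a Debye cloud]{Nonlinear Landau damping around the Debye cloud of an arbitrarily large moving point charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the screened Vlasov-Poisson system on $\R^3\times\R^3$, with a Maxwellian plasma of positive density at infinity, coupled to a repulsive point charge that is free to move. For every value of the charge and of its mass, we prove that the equilibrium formed by the charge at rest and its Debye cloud is asymptotically stable under small localized $C^1$ perturbations, with no symmetry assumption. The charge comes to rest, the plasma scatters, and the perturbations of the density and of the field decay like $t^{-3+}$. For the density, the exponent $3$ cannot be improved. The equilibrium is far from every homogeneous state, its field is unbounded, and its characteristics are not close to straight lines. The Penrose criterion is replaced by a Liouville theorem for the linearized system.
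\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Landau Damping}
A collisionless plasma has no dissipation, and yet its electric field can decay. Landau \cite{L} found this effect for the linearized equation, and Mouhot and Villani \cite{MV} proved it for the nonlinear equation on the torus. In the whole space with screened interactions, damping near Penrose-stable homogeneous equilibria is due to Bedrossian, Masmoudi and Mouhot \cite{BMM}. It was refined by Han-Kwan, Nguyen and Rousset \cite{HNR} and by Huang, Nguyen and Xu \cite{HNX}. For unscreened interactions near the Poisson equilibrium, see \cite{IPWW,IN}.

Wang, Xiao and Xiong \cite{WXX} recently went beyond small perturbations. They proved damping for the screened two-species system with large initial distributions, provided that the two distributions almost coincide. This hypothesis keeps the net charge and the field small, so particles still travel along almost straight lines. It leaves open whether damping survives when the net charge and the field are themselves large. One is then led to inhomogeneous equilibria, for which the available results are mostly linear \cite{D,FHR,We} or concern long finite time intervals \cite{CL}. See also \cite{FRS} for the Vlasov-HMF model.

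The basic example of a large net charge is a point charge immersed in a plasma. Physics predicts that the plasma surrounds it with a Debye cloud and stops it by friction. We prove that this state is asymptotically stable for the system
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\partial_tF+v\cdot\nabla_xF-\nabla_x\big(\Psi+QW(x-\xi(t))\big)\cdot\nabla_vF=0,\\
&\Psi=W*\Big(\int_{\R^3}F\,dv-1\Big),\qquad M\ddot\xi=-Q\nabla\Psi(t,\xi).
\end{aligned}\right.
\end{equation}
Here $W(x)=e^{-|x|}/(4\pi|x|)$ is the kernel of $(I-\Delta)^{-1}$, and $\xi(t)$ is the position of a particle of charge $Q>0$ and mass $M>0$.

The closest earlier results are the following. For the unscreened system with a plasma of finite mass, Marchioro, Miot and Pulvirenti \cite{MMP} proved global existence. Pausader and Widmayer \cite{PW}, and Pausader, Widmayer and Yang \cite{PWY}, proved the asymptotic stability of a point charge \emph{in vacuum}. At positive density, Arroyo-Rabasa and Winter \cite{AW} constructed stationary Debye clouds. H\"ofer and Winter \cite{HW} treated \eqref{VP} with a smoothed potential for the charge and proved the stopping power law for a fast charge. Their theorem ends before the charge becomes slow, and they list the singular potential and the regime of moderate speeds among the open problems. We treat the last stage of the motion, up to $t=\infty$, with the singular potential and with no small coupling constant. To our knowledge, asymptotic stability under general perturbations was not known for a point charge in a plasma of positive density.

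\subsection{Main Result}
Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. When the charge rests at the origin, the thermal equilibrium of \eqref{VP} is
\begin{equation}\label{eq}
F_*(x,v)=\mu(v)n(x),\qquad n=e^{-\Phi},\qquad \Phi=QW+W*(n-1).
\end{equation}
The radial potential $\Phi$ is constructed in Lemma~\ref{Phi}. Put
\[
f(t,x,v)=F(t,x,v)-F_*(x-\xi(t),v),\qquad u=\dot\xi .
\]
A radial cloud exerts no force at its center, so \eqref{VP} becomes
\begin{equation}\label{VPf}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\big(E-\nabla\Phi(x-\xi)\big)\cdot\nabla_vf
=F_*(x-\xi,v)\big(v\cdot E-u\cdot\nabla\Phi(x-\xi)\big),\\
&E=-\nabla\phi,\qquad\phi=W*\rho,\qquad\rho=\int_{\R^3}f\,dv,\qquad M\dot u=QE(t,\xi).
\end{aligned}\right.
\end{equation}
We prescribe $f(0)=f_{\rm in}\in C^1$, $\xi(0)=0$ and $u(0)=u_{\rm in}$. The size of the data is
\[
\eps:=|u_{\rm in}|+\sup_{x\ne0,\,v}\ \jb x^5F_*^{-1/2}\big(|f_{\rm in}|+|\nabla_{x,v}f_{\rm in}|\big).
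\]

We write $\jb x=(1+|x|^2)^{1/2}$ and $\jb{t,x}=(1+t^2+|x|^2)^{1/2}$. Fix $0<\delta\le1/20$ and set
\[
p=3-4\delta,\qquad q=1+\delta,\qquad w(t,x)=\jb{t,x}^{-p}\jb x^{-q}.
\]
Let $\B$ be the space of $C^1$ vector fields with finite norm $\|E\|_\B=\sup_x\jb x^{p+q}(|E|+|\nabla E|)$. A \emph{strong solution} on $[0,T]$ is a solution of \eqref{VPf} with $E\in C([0,T];\B)$, $\xi\in C^2$, and $F$ constant along characteristics.

\begin{theorem}\label{main}
Let $Q>0$, $M>0$ and $0<\delta\le 1/20$ be arbitrary. There are $\eps_0>0$ and $C$, depending only on $Q,M,\delta$, such that for $\eps\le\eps_0$ the system \eqref{VPf} has a unique global strong solution. It satisfies
\begin{gather}
|E(t,x)|+|\nabla E(t,x)|\le C\eps\jb{t,x}^{-3+4\delta}\jb x^{-1-\delta},\label{m1}\\
\sup_x\int_{\R^3}\jb v|f(t,x,v)|\,dv+|\dot\xi(t)|\le C\eps\jb t^{-3+4\delta}.\label{m2}
\end{gather}
In particular, the charge comes to rest at a point $\xi_\infty$, and
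\[
|\xi(t)-\xi_\infty|+\|F(t)-F_*(\cdot-\xi_\infty,\cdot)\|_{L^\infty_xL^1_v}\le C\eps\jb t^{-2+4\delta}.
\]
\end{theorem}

\begin{corollary}\label{cor}
The solution of Theorem~\ref{main} has the following properties.

(i) There is a function $F_\infty$ such that $F(t,x+tv,v)=F_\infty(x,v)+O(t^{-1+4\delta})$ as $t\to\infty$, uniformly on compact subsets of $\{v\ne0\}$.

(ii) If $\iint f_{\rm in}\ne0$, then $\liminf_{t\to\infty}t^{3+12\delta}\|\rho(t)\|_{L^\infty}>0$.
\end{corollary}

\begin{remark}
The state $F_*$ is not a perturbation of a homogeneous one. Its density vanishes at the charge and, for large $Q$, is below $1/2$ on a ball of radius comparable to $\log Q$. Particles of every energy are deflected through angles of order one. No spectral or Penrose-type hypothesis is made on $F_*$; its linear stability is part of the proof.
\end{remark}

\begin{remark}
The perturbation of $F_*$ and the initial speed of the charge are assumed small, and $\eps_0$ comes from a compactness argument. We do not treat the passage from the fast regime of \cite{HW} to the slow one, nor unscreened interactions. The sign $Q>0$ is essential. For $Q<0$ the Boltzmann factor is not locally integrable, and attractive charges are known to admit non-unique stationary states \cite{Wi}.
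\end{remark}

\subsection{Key Challenges and Proof Strategy}
The linearized operator at $F_*$ is not a convolution, so no Fourier formula inverts it. It is also not a small perturbation of the operator at $\mu$. In addition, the singularity of $\Phi$ and the slow particles both obstruct the usual Gronwall estimates on characteristics. The proof has three parts.

First, virial and Morawetz inequalities show that no particle lingers near the charge. A Gronwall argument with a variable rate then gives almost sharp bounds on the derivatives of the flow, uniformly down to zero energy (Section~\ref{s2}).

Second, we invert only the homogeneous part of the operator. Seen from a point $x$, the particles deflected by the charge fill a solid angle of order $\jb x^{-2}$. As a result, if $\N$ denotes the norm associated with the weight $w$, then
\[
|E|+|\nabla E|\lesssim(\eps+\N)\,w(t,x)\jb x^{-\delta/4}.
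\]
There is no small constant in front of $\N$, but the last factor shows that the norm is attained near the charge.

Third, if the bound $\N\lesssim\eps$ failed, rescaling and translating in time would produce a nonzero bounded ancient solution of the linearized system. We exclude such solutions. The energy identity forbids a time-harmonic solution to radiate. Fast particles measure the X-ray transform of its potential, which must therefore vanish. The same argument accounts for the friction on the charge.

Several ideas come from earlier work. The Lagrangian scheme and the straightening of characteristics are from \cite{HNR}. H\"older norms for the density and pointwise resolvent bounds appear in \cite{HNX,HW,WXX}. The distinction between deflected and undeflected characteristics is used in \cite{HW}, and the energy relative to the charge in \cite{MMP}. The reduction of asymptotic stability to a Liouville theorem follows Martel and Merle \cite{MM}. Relaxation of a particle through the absence of radiation is in the spirit of \cite{KSK}.

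\subsection{Preliminary Lemmas}
Constants $C$ and $c>0$, including those implicit in $\lesssim$, depend on $Q,M,\delta$ and may change from line to line. The letter $\nu$ denotes an arbitrarily small positive number, on which they may also depend. We set
\[
\alpha=\delta/20,\qquad\gamma=(p-1)/2=1-2\delta,\qquad
[\psi]_\beta(x)=\sup_{0<|h|\le1}|h|^{-\beta}|\psi(x+h)-\psi(x)|.
\]
For a point $(t,x,v)$ and $0\le s\le t$ we always write
\begin{gather*}
r=\jb x,\qquad R=\jb{t,x},\qquad m=\jb{x-tv},\qquad\ell=t-s,\qquad L=\log(2+\ell),\\
\bar\X(s)=x-(t-s)v,\qquad d=\min_{s\le\tau\le t}|\bar\X(\tau)|,\qquad d_\infty=\inf_{a\ge0}|x-av|\le d .
\end{gather*}
The next three lemmas are proved in Section~\ref{s6}.

\begin{lemma}\label{Phi}
Equation \eqref{eq} has a radial solution, smooth for $x\ne0$, such that
\begin{gather*}
\frac{Qe^{-\sqrt2|x|}}{4\pi|x|}\le\Phi\le QW,\qquad -x\cdot\nabla\Phi=|x||\nabla\Phi|\ge\Phi,\\
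|\nabla\Phi|\lesssim(1+\Phi)\Phi,\qquad|\nabla^2\Phi|\lesssim(1+\Phi)|\nabla\Phi|.
\end{gather*}
\end{lemma}

\begin{lemma}\label{field}
Let $0<\beta<1$ and let $\omega>0$ satisfy $\omega(x+y)\le C\jb y^C\omega(x)$. If $\rho$ is bounded and $[\rho]_\beta\le\omega$, then $E=-\nabla W*\rho$ satisfies $|E|+|\nabla E|+[\nabla E]_\beta\lesssim\omega$.
\end{lemma}

\begin{lemma}\label{int}
For $t>0$ and $v\neq0$,
\begin{gather}
\int_0^tw(s,\bar\X(s))\,ds\lesssim\jb v^pm^{-p},\qquad
\int_0^{t/2}w(s,\bar\X(s))\,ds\lesssim m^{1-p-q}\quad\text{if }m\ge4r,\label{i1}\\
\int_0^t(1+s)^2w(s,\bar\X(s))\,ds\lesssim\frac{1+t}R\,\frac{\jb v^2}{|v|}\,m^{2-p}.\label{i2}
\end{gather}
For $a>3$, $j\in\{0,1\}$ and $K\ge1$,
\begin{gather}
\int e^{-c|v|^2}|v|^{-j}m^{-a}\,dv\lesssim R^{j-3}r^{-j},\label{i3}\\
\int_{\{m\le K\}}e^{-cd_\infty}\,dv\lesssim t^{-3}K(1+K/r)^2,\label{i4}\\
\int_0^\infty\!\!\int(1+\ell)^{4\alpha}e^{-cd_\infty-c|v|^2}\jb{x-\ell v}^{-q}\,dv\,d\ell\lesssim r^{-2+4\alpha}.\label{i5}
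\end{gather}
\end{lemma}

Section~\ref{s2} sets up the bootstrap and studies the characteristics. Sections~\ref{s3} and~\ref{s4} contain the finite-time and the large-time estimates. The bootstrap is closed in Section~\ref{s5}.

\section{Bootstrap Framework and Characteristic Estimates}\label{s2}
\subsection{Bootstrap Assumptions}
From now on $\eps\le1$. Given $E\in C([0,T];\B)$, let $\xi$ solve $M\ddot\xi=QE(t,\xi)$ with the prescribed initial values. The bootstrap assumption is
\begin{equation}\label{BA}
\N=\N_T:=\sup_{0\le t\le T}\Big(\sup_x\frac{|E|+|\nabla E|}{w}+\jb t^p|u|\Big)\le\eps_1,
\end{equation}
where $\eps_1=\eps_1(Q,M,\delta)$ is small. Note that $\N_T$ is continuous in $T$. The estimates of this section use only
\begin{equation}\label{H}
|E|+|\nabla E|\le\N w,\qquad|\dot\xi|+|\ddot\xi|\lesssim\N\jb t^{-p},\qquad\xi(0)=0,\qquad\N\le\eps_1.
\end{equation}

\begin{proposition}[Local well-posedness]\label{lwp}
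One has $\N_0\lesssim\eps$. A strong solution on $[0,T]$, $T\ge0$, with $\N_T\le\eps_1/2$ extends to $[0,T+\tau]$, where $\tau>0$ depends only on $Q,M,\delta$ and an upper bound for $T$. Two strong solutions with the same data that satisfy \eqref{BA} coincide.
\end{proposition}

The proof is given in Section~\ref{s6}.

\subsection{Estimates on the Characteristic Flow}
For $x\ne\xi(t)$, let $\Z(s)=(\X(s),\V(s))$ solve
\[
\dot\X=\V,\qquad\dot\V=E(s,\X)-\nabla\Phi(\X-\xi(s)),\qquad\Z(t)=(x,v).
\]
Let $\widetilde\Z=(\widetilde\X,\widetilde\V)$ solve the same problem without the term $\nabla\Phi$. The relative position $y=\X-\xi$ satisfies
\[
\ddot y=-\nabla\Phi(y)+b,\qquad|b(\tau)|\lesssim\N\jb\tau^{-p}.
\]
Put $\lambda(\tau)=(|\dot y|^2+2\Phi(y))^{1/2}$, and write $\lambda$ for $\lambda(t)$.

\begin{lemma}\label{escape}
The characteristics never meet the charge. For $0\le s\le t\le T$,
\begin{gather}
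|\lambda(s)-\lambda(t)|\le\int_s^t|b|\lesssim\N\jb s^{1-p},\label{e1}\\
\int_s^t|\nabla\Phi(y)|\,d\tau\le\lambda(s)+\lambda(t)+\int_s^t|b|,\label{e2}\\
(t-s)\lambda(t)\lesssim1+|y(s)|+|y(t)|.\label{e3}
\end{gather}
\end{lemma}
\begin{proof}
Since $\lambda(\tau)\dot\lambda(\tau)=\dot y\cdot b$, we have \eqref{e1}, and $\Phi(y)$ stays bounded. Let $\varrho=|y|$. By Lemma~\ref{Phi},
\[
\ddot\varrho\ge|\nabla\Phi(y)|-|b|,\qquad(\varrho^2)''\ge\lambda(\tau)^2-2\varrho|b|.
\]
Integrating the first inequality gives \eqref{e2}.

The Dirichlet Green function of $[s,t]$ is at most $\tau-s\le\tau$ in the integration variable $\tau$, and $\int\tau|b|\lesssim1$ because $p>2$. The first inequality therefore also gives
\[
\bar\varrho:=\max_{[s,t]}\varrho\le\max(\varrho(s),\varrho(t))+C.
\]
Integrate the second inequality against $\Gamma(\tau)=\frac12\min(\tau-s,t-\tau)$. This yields $\int\Gamma\lambda(\tau)^2d\tau\le\bar\varrho^2+C\bar\varrho$. On the right half of $[s,t]$ we have $\tau\ge\ell/2$, so $\lambda(\tau)\ge\lambda-C/\ell$ by \eqref{e1}. Hence $\ell^2(\lambda-C/\ell)_+^2\lesssim(1+\bar\varrho)^2$, which is \eqref{e3}.
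\end{proof}

Although $\X$ is not close to the straight line $\bar\X$, its distance to the origin is almost bounded below by that of $\bar\X$.

\begin{lemma}\label{compare}
For $0\le s\le t\le T$,
\begin{equation}\label{c1}
|\widetilde\X(s)-\bar\X(s)|+|\widetilde\V(s)-v|\lesssim\N,\qquad\jb{\bar\X(s)}\lesssim L\jb{\X(s)}.
\end{equation}
There is $C_0\ge10$ such that, if $d\ge C_0L$, then
\begin{equation}\label{c2}
\sup_{s\le\tau\le t}|\Z(\tau)-\widetilde\Z(\tau)|\le C(1+\ell)^2e^{-d}\le\tfrac12.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from $\int(1+\tau)\|E(\tau)\|_\infty d\tau\lesssim\N$.

For the second, let $s_1$ be the last time in $[s,t]$ at which $|y|\le2L$, and let $s_1=s$ if there is none. On $(s_1,t]$ we have $|\nabla\Phi(y)|\lesssim(2+\ell)^{-2}$. Therefore
\[
|\X(s_1)-\bar\X(s_1)|+(s_1-s)|\V(s_1)-v|\lesssim1.
\]
This suffices if $s_1=s$. Otherwise $|y(s_1)|\le2L$, and \eqref{e3} on $[s,s_1]$ gives
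\[
|\bar\X(s)|\lesssim L+(s_1-s)|\V(s_1)|\lesssim L+(s_1-s)\lambda(s_1)\lesssim L+|\X(s)|.
\]

For \eqref{c2}, as long as $|\X-\widetilde\X|\le1$ we have $|y|\ge d-2$, and so $|\nabla\Phi(y)|\lesssim e^{-d}$. Subtract the integral equations for $\Z$ and $\widetilde\Z$, and absorb the difference of the fields using $\int(1+\tau)\|\nabla E\|_\infty d\tau\lesssim\eps_1$. This gives the first inequality in \eqref{c2}. For large $C_0$ the second follows, and it closes the continuity argument.
\end{proof}

Any derivative $J$ of $\X$ with respect to $(x,v)$ solves
\begin{equation}\label{J}
\ddot J=\big(\nabla E(\tau,\X)-\nabla^2\Phi(y)\big)J.
\end{equation}
We write $k(\tau)=|\nabla E(\tau,\X)|+|\nabla^2\Phi(y)|$.

\begin{lemma}\label{var}
(i) Every solution of \eqref{J} satisfies
\begin{equation}\label{v1}
|J(s)|+|\dot J(s)|\lesssim e^{C(\lambda+\sqrt L)}(1+\lambda\ell)\big(|J(t)|+(1+\ell)|\dot J(t)|\big).
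\end{equation}
(ii) Let $t\ge2$, $\Lambda=C_0\log(2+t)$ and $r\ge10(m+\Lambda)$. Then $\mathcal D=\partial_{x_i}+t^{-1}\partial_{v_i}$ satisfies
\begin{equation}\label{v2}
|\mathcal D\Z(s)|\lesssim t^\nu e^{C\lambda}\,\frac{m^2+s|v|}r,\qquad0\le s\le t.
\end{equation}
Both statements hold for $\widetilde\Z$, with $|v|$ in place of $\lambda$.
\end{lemma}
\begin{proof}
(i) Let $s_0$ be the first time in $[s,t]$ with $\jb{s_0}^{1-p}\le\lambda$. On $[s,s_0)$, or on all of $[s,t]$ if there is no such time, \eqref{e1} gives $\lambda(\tau)\lesssim\jb\tau^{1-p}$. There $|\nabla^2\Phi(y)|\lesssim\Phi(y)\lesssim\jb\tau^{2-2p}$, so $k\lesssim\jb\tau^{-p}$.

On $[s_0,t]$ we have $\lambda/2\le\lambda(\tau)\le2\lambda$, and $\int_{s_0}^t|\nabla\Phi(y)|\lesssim\lambda$ by \eqref{e2}. Let $I_0\supset I_1$ be the smallest closed intervals containing the times in $[s_0,t]$ at which $|y|\le2L$, respectively $|y|\le1$. They may be empty, and we take them empty if $s_0$ does not exist. By \eqref{e3},
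\[
|I_0|\lesssim L/\lambda,\qquad|I_1|\lesssim1/\lambda.
\]
If $I_1$ is not empty, then $\lambda\gtrsim1$. Lemma~\ref{Phi} now gives, on $[s,t]$,
\[
k\lesssim(1+\ell)^{-2}+\jb\tau^{-p}+\big(\mathbf 1_{I_0}+\lambda^2\mathbf 1_{I_1}\big)|\nabla\Phi(y)|.
\]
Define
\[
\sigma(\tau)=(1+\ell)^{-1}+\jb\tau^{-p/2}+\lambda L^{-1/2}\mathbf 1_{I_0}+\lambda^2\mathbf 1_{I_1},\qquad
Y=|J|+|\dot J|/\sigma.
\]
Comparing term by term, and using $p>2$, we find
\[
\int_s^t(\sigma+k/\sigma)\,d\tau\lesssim1+\sqrt L+\lambda.
\]
Between its jumps $\sigma$ is nonincreasing, so $-\dot Y\le(\sigma+k/\sigma)Y$. Going backward in time, $Y$ decreases at the right endpoints of $I_0$ and $I_1$. At the left endpoint of $I_1$ it is multiplied by at most $1+\lambda\sqrt L$, and at that of $I_0$ by at most $1+2\lambda(1+\ell)$. Finally $Y(t)\le|J(t)|+(1+\ell)|\dot J(t)|$ and $\sigma\lesssim1+\lambda^2$. This proves \eqref{v1}.

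(ii) Here $0.8r\le t|v|\le1.1r$. Put $s_1=2(m+\Lambda)/|v|\le t/4$. For $\tau\in[s_1,t]$,
\[
|\bar\X(\tau)|\ge\tau|v|/2\ge\Lambda.
\]
By Lemma~\ref{compare}, $|\X-\bar\X|\le1$ on this interval. It follows that $\tau^2k(\tau)\lesssim(\tau|v|)^{-q}$ there, so $\int_{s_1}^t\tau^2k\lesssim s_1$. Since $J=\mathcal D\X$ has $J(t)=t\dot J(t)$, a unit vector, we have
\[
\frac{|J(\tau)|}\tau\le\frac1t+\frac1{s_1}\int_\tau^t\tau'^2k(\tau')\frac{|J(\tau')|}{\tau'}\,d\tau'.
\]
Gronwall's inequality gives $|J(\tau)|\lesssim\tau/t$, and then $|\dot J(\tau)|\lesssim1/t$. This implies \eqref{v2} for $s\ge s_1$.

For $s\le s_1$, apply (i) on $[s,s_1]$. Since $r\ge10\Lambda$, we have $\lambda\le|v|+C/t$. Hence $s_1\lambda(s_1)\lesssim m+\Lambda$ by \eqref{e1}. Also $(1+s_1)/t\lesssim(|v|+m+\Lambda)/r$. As $e^{C\sqrt L}\Lambda^2\lesssim t^\nu$, we obtain \eqref{v2}.

For $\widetilde\Z$ we have $\int(1+\tau)k\lesssim1$. Then (i) follows directly from Gronwall's inequality, and the proof of (ii) is unchanged.
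\end{proof}

\section{Finite-Time Estimates}\label{s3}
We shall need to treat the field that drives the flow separately from the field in the source term. Let $(E,\xi)$ satisfy \eqref{H}. Let $\E(s,x)$ and $\upsilon(s)$ satisfy
\begin{equation}\label{source}
|\E|+|\nabla\E|+|\upsilon|e^{-|x|/2}\lesssim\varpi(s,x),\qquad\text{where }\varpi=w\text{ or }\varpi=\jb x^{-q}.
\end{equation}
Define
\begin{equation}\label{g}
g(s,x,v)=F_*(x-\xi,v)\big(v\cdot\E-\upsilon\cdot\nabla\Phi(x-\xi)\big),\qquad g^0(s,x,v)=\mu(v)\,v\cdot\E.
\end{equation}
For the nonlinear problem we take $(\E,\upsilon)=(E,u)$, which satisfies \eqref{source} with $\varpi=w$ after division by $\N$. In that case
\begin{equation}\label{duh}
f(t,x,v)=f_{\rm in}(\Z(0))+\int_0^tg(s,\Z(s))\,ds.
\end{equation}
With $j=\int vf\,dv$, integration of \eqref{VPf} in $v$ gives
\begin{equation}\label{cont}
\partial_t\rho+\nabla\cdot j=u\cdot\nabla n(x-\xi).
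\end{equation}

\begin{lemma}\label{point}
Let $H(x,v)$ be either $g(s,\Z(s))$ or $g^0(s,\widetilde\Z(s))$. Then
\begin{equation}\label{p1}
|H|+(1+\ell)^{-2}|\nabla_{x,v}H|\lesssim(1+\ell)^\nu e^{-c|v|^2}\varpi(s,\bar\X(s)).
\end{equation}
Under the hypotheses of Lemma~\ref{var}(ii),
\begin{equation}\label{p2}
|\mathcal DH|\lesssim t^\nu\,\frac{m^2+s|v|}r\,e^{-c|v|^2}\varpi(s,\bar\X(s)).
\end{equation}
The same bounds hold for $H=f_{\rm in}(\Z(0))$, with $s=0$ and $\varpi=\eps\jb x^{-5}$.
\end{lemma}
\begin{proof}
Lemma~\ref{Phi} gives $|g|+|\nabla_{x,v}g|\lesssim F_*^{1/2}(x-\xi,v)\varpi$. Likewise $|g^0|+|\nabla_{x,v}g^0|\lesssim\mu^{1/2}\varpi$. By \eqref{e1}, $F_*^{1/2}(y(s),\V(s))\lesssim e^{-c\lambda^2}$, and $\lambda\ge|v|-1$. This Gaussian absorbs the factor $e^{C\lambda}$ in Lemma~\ref{var}. By \eqref{c1}, $\varpi(s,\X(s))\lesssim L^5\varpi(s,\bar\X(s))$. The chain rule and Lemma~\ref{var} finish the proof.
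\end{proof}

The proof also shows that $g(s,\Z(s))$ and $f_{\rm in}(\Z(0))$ tend to zero with their gradients as $x\to\xi(t)$. We extend them by zero to $C^1$ functions.

\begin{proposition}\label{finite}
Let $E$ satisfy \eqref{BA} with $T\le T_0$. Define $f$ by \eqref{duh}, and put $\mathscr F[E]=-\nabla W*\int f\,dv$. Then, for $t,t'\in[0,T]$,
\begin{gather}
\|\mathscr F[E](t)\|_\B\le C(T_0)\Big(\eps+\int_0^t\|E(s)\|_\B\,ds\Big),\label{f1}\\
\|\mathscr F[E](t)-\mathscr F[E](t')\|_\B\le C(T_0)|t-t'|^{1/2},\qquad[\nabla\mathscr F[E](t)]_{1/2}\le C(T_0).\label{f2}
\end{gather}
If $E$ is the field of a strong solution, then $\|E(t)\|_\B+|u(t)|\le C(T_0)\eps$ on $[0,T]$.
\end{proposition}
\begin{proof}
On $[0,T_0]$ the weight $w$ is comparable to $\jb x^{-p-q}$, and $|u(t)|\lesssim\eps+\int_0^t\|E\|_\B$. Lemma~\ref{point}, applied at each time $s$, gives
\[
|f|+|\nabla_{x,v}f|\le C(T_0)e^{-c|v|^2}\jb x^{-p-q}\Big(\eps+\int_0^t\|E\|_\B\,ds\Big).
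\]
Lemma~\ref{field} yields \eqref{f1} and the second bound in \eqref{f2}. By \eqref{cont}, $|\partial_t\rho|\le C(T_0)\jb x^{-p-q}$. Thus $[\rho(t)-\rho(t')]_{1/2}\le C(T_0)|t-t'|^{1/2}\jb x^{-p-q}$, and Lemma~\ref{field} gives the first bound in \eqref{f2}. The last assertion follows from \eqref{f1} and Gronwall's inequality.
\end{proof}

\section{Large-Time Analysis}\label{s4}
\subsection{Characteristic Representation of the Charge Density}
Consider a strong solution satisfying \eqref{BA}. Integrating \eqref{duh} in $v$, we write
\begin{equation}\label{dec}
\rho=\mathcal LE+S,\qquad S=D+A+B,
\end{equation}
where
\begin{align*}
\mathcal LE&=\int_0^t\!\!\int g^0(s,\bar\X(s),v)\,dv\,ds,& D&=\int f_{\rm in}(\Z(0))\,dv,\\
A&=\int_0^t\!\!\int I\,dv\,ds,& I&=g(s,\Z(s))-g^0(s,\widetilde\Z(s)),\\
B&=\int_0^t\!\!\int\big(g^0(s,\widetilde\Z(s))-g^0(s,\bar\X(s),v)\big)\,dv\,ds.
\end{align*}
The term $A$ contains the effect of the charge; it is of first order in the perturbation and has no small factor. The term $B$ is quadratic.

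A Fourier transform in $x$ shows that $\mathcal LE=-\mathcal K*_{(t,x)}\rho$, where
\[
\widehat{\mathcal K}(t,k)=\jb k^{-2}\,t|k|^2e^{-t^2|k|^2/2}\mathbf 1_{t>0}.
\]
The following resolvent bound is known \cite{HNX,HW}; we include a proof in Section~\ref{s6}. Here $\dot\Delta_j$ are the homogeneous Littlewood--Paley projections in $x$.

\begin{lemma}\label{kernel}
There is a kernel $\G$ supported in $t\ge0$ such that $\G+\mathcal K+\mathcal K*_{(t,x)}\G=0$ and
\[
|\G|+|\mathcal K|\lesssim(t+|x|)^{-2}\jb{t,x}^{-2}.
\]
For each $j$, both $\dot\Delta_j\G$ and $\dot\Delta_j\mathcal K$ belong to $L^1(\R^4)$. If $a\ge0$, $0<a'<3$ and $a+a'<4$, then, with the convolution taken over $\R^4$,
\begin{equation}\label{conv}
|\G|*_{(t,x)}\big(R^{-a}r^{-a'}\big)\lesssim R^{-a}r^{-a'}\log(1+r).
\end{equation}
\end{lemma}

Both kernels are integrable on $[0,T]\times\R^3$. Extending all functions by zero to $t<0$, we obtain
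\begin{equation}\label{rep}
\rho=S+\G*_{(t,x)}S.
\end{equation}
We also need a bound that uses no cancellation.

\begin{lemma}\label{rough}
One has $\sup_x\int\jb v|f|\,dv\lesssim(\eps+\N)\jb t^{-p}$. For $t\ge2$, the data term in \eqref{duh} and the integral over $s\le t/2$ contribute at most $C(\eps+\N)t^{-p-\delta/2}$.
\end{lemma}
\begin{proof}
We use \eqref{p1}. The case $t\le2$ is clear. For $s\ge t/2$ we have $w(s,y)\lesssim t^{-p}\jb y^{-q}$, and
\begin{equation}\label{lag}
\sup_x\int e^{-c|v|^2}\jb{x-\ell v}^{-q}\,dv\lesssim(1+\ell)^{-q}.
\end{equation}
This is integrable against $(1+\ell)^\nu d\ell$. For $s\le t/2$, change variables from $v$ to $\bar\X(s)$, and use $\|w(s)\|_{L^1}\lesssim\jb s^{-1+3\delta}$. The contribution is $O(\N t^{-3+3\delta+\nu})$. The data contribute $O(\eps t^{-3+\nu})$.
\end{proof}

\subsection{H\"older Estimates for the Charge Density}
For $|h|\le1$ and $0\le\theta\le1/\max(1,\ell)$, put
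\[
\Delta_hH=H(x+h,v+\theta h)-H(x,v).
\]
The integral $\int\Delta_hH\,dv$ does not depend on $\theta$. The shift moves each point of the segment $\bar\X([s,t])$ by at most $1$. It therefore changes the majorants below only by bounded factors.

\begin{lemma}\label{Ilem}
Let $g,g^0$ be as in \eqref{source}--\eqref{g}. Then
\begin{equation}\label{I1}
|I|+|h|^{-\alpha}|\Delta_hI|\lesssim(1+\ell)^{4\alpha}e^{-cd-c|v|^2}\varpi(s,\bar\X(s)).
\end{equation}
If $t\ge2$ and $\theta=1/t$, then also
\begin{align}
|\Delta_hI|&\lesssim|h|^\alpha t^{5\alpha}(m^2/r)^\gamma e^{-cd-c|v|^2}\varpi(s,\bar\X(s)),\label{I2}\\
|\Delta_h(f_{\rm in}(\Z(0)))|&\lesssim\eps|h|^\alpha t^{5\alpha}(m^2/r)^\gamma e^{-c|v|^2}m^{-5}.\label{I3}
\end{align}
\end{lemma}
\begin{proof}
Abbreviate $P=e^{-c|v|^2}\varpi(s,\bar\X(s))$. If $d\ge C_0L$, then \eqref{c2} and the exponential decay of $\Phi$ give
\[
|I|\le|(g-g^0)(s,\Z(s))|+|g^0(s,\Z(s))-g^0(s,\widetilde\Z(s))|\lesssim(1+\ell)^2e^{-d/2}P.
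\]
If $d\le C_0L$, then $(2+\ell)^{C_0/2}e^{-d/2}\ge1$. Together with \eqref{p1}, this shows that $|I|\lesssim(1+\ell)^Ce^{-d/2}P$ in all cases. Taking a geometric mean with \eqref{p1}, we find
\begin{equation}\label{I0}
|I|\lesssim(1+\ell)^\nu e^{-cd}P,\qquad c=c(\nu)>0.
\end{equation}
On the other hand, $|\Delta_hI|\lesssim|h|(1+\ell)^{2+\nu}P$ by \eqref{p1}. A geometric mean with weights $1-\alpha$ and $\alpha$ gives \eqref{I1}.

Let $\Lambda$ be as in Lemma~\ref{var}. If $r\le11(m+\Lambda)$, then $m^2/r\gtrsim1/\Lambda$, and \eqref{I2} follows from \eqref{I1}. Otherwise \eqref{p2} applies all along the shift. Since $s|v|\le m+d$, it gives
\[
|\Delta_hI|\lesssim|h|\,t^\nu(1+d)(m^2/r)P.
\]
Take the geometric mean with \eqref{I0}, with weight $\gamma$ on this bound. The factor $e^{-cd}$ absorbs the power of $1+d$, and \eqref{I2} follows. The same two interpolations, without the factors involving $d$, give \eqref{I3}.
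\end{proof}

\begin{proposition}\label{key}
Every strong solution satisfying \eqref{BA} obeys
\begin{equation}\label{K}
|E|+|\nabla E|+[\nabla E]_\alpha\lesssim(\eps+\N)\,w(t,x)\jb x^{-\delta/4}.
\end{equation}
\end{proposition}
\begin{proof}
We shall prove that
\begin{equation}\label{KS}
[S]_\alpha\lesssim(\eps+\N)R^{-p}r^{-1-3\delta/2}.
\end{equation}
Then \eqref{rep} and \eqref{conv} give $[\rho]_\alpha\lesssim(\eps+\N)R^{-p}r^{-1-5\delta/4}$, and Lemma~\ref{field} gives \eqref{K}. We shall use the inequality
\begin{equation}\label{expo}
R^{-3+5\alpha}r^{-\gamma}\log(1+r)\le R^{-p}r^{-1-7\delta/4}\log(1+r)\lesssim R^{-p}r^{-1-3\delta/2}.
\end{equation}

\medskip
\emph{Step 1. Estimate for $D$.} If $t\le2$, then $|\nabla D|\lesssim\eps r^{-5}$ by \eqref{p1}. If $t\ge2$, integrate \eqref{I3} in $v$. Since $5-2\gamma>3$, \eqref{i3} gives $[D]_\alpha\lesssim\eps R^{-3+5\alpha}r^{-\gamma}$. Both bounds are sufficient.

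\medskip
\emph{Step 2. Estimate for $A$.} Since $R\lesssim\jb t\jb v(1+d)$, the exponential factors in \eqref{I1} and \eqref{I2} satisfy
\[
e^{-cd-c|v|^2}\lesssim(\jb t/R)^3e^{-c'd_\infty-c'|v|^2}.
\]

Consider first the times $s\ge t/2$, or all times if $t\le2$. There $w(s,y)\lesssim\jb t^{-p}\jb y^{-q}$. By \eqref{I1} and \eqref{i5}, they contribute at most $C\N R^{-p}r^{-2+4\alpha}$ to $[A]_\alpha$.

Now let $t\ge2$ and $s\le t/2$, and take $\theta=1/t$. Divide the velocities into shells $m\sim K$, where $K\ge1$ is dyadic. On $\{m\le4r\}$ we use \eqref{I2}, the first bound in \eqref{i1}, and \eqref{i4}. Since $2\gamma=p-1$, the contribution is at most a constant times
\[
\N(t/R)^3t^{5\alpha}r^{-\gamma}\sum_{K\lesssim r}K^{2\gamma-p}\,t^{-3}K\lesssim\N R^{-3+5\alpha}r^{-\gamma}\log(1+r).
\]
On $\{m\ge4r\}$ we have $|v|\gtrsim m/t$. We use \eqref{I1}, the second bound in \eqref{i1}, and \eqref{i4}. Since $4-p-q=3\delta$, the contribution is at most a constant times
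\[
\N(t/R)^3t^{4\alpha}\sum_KK^{1-p-q}\,t^{-3}K^3r^{-2}e^{-cK^2/t^2}\lesssim\N R^{-3}t^{4\alpha+3\delta}r^{-2}\lesssim\N R^{-p}r^{-2}.
\]
In view of \eqref{expo}, all three contributions are consistent with \eqref{KS}.

\medskip
\emph{Step 3. Estimate for $B$.} Put
\[
\mathcal D'=\partial_{x_i}+(1+t)^{-1}\partial_{v_i},\qquad
\kappa(s)=\int_s^t(1+\tau)^2w(\tau,\bar\X(\tau))\,d\tau.
\]
We may compute $\partial_{x_i}B$ by applying $\mathcal D'$ under the integral. Write $\mathcal D'\widetilde\X(\tau)=\frac{1+\tau}{1+t}\mathbf e_i+J_1(\tau)$, so that $J_1(t)=\dot J_1(t)=0$. The variational equation, \eqref{c1} and $\int(1+\tau)\|\nabla E\|_\infty d\tau\lesssim\eps_1$ give
\[
|J_1(s)|+|\dot J_1(s)|\lesssim\N\kappa(s)/(1+t).
\]
Let $\chi=((1+s)\partial_{x_i}+\partial_{v_i})g^0$, and let
\[
\mathcal R=\N^2\int_0^t\!\!\int e^{-c|v|^2}w(s,\bar\X(s))\kappa(s)\,dv\,ds.
\]
Then
\begin{equation}\label{Bd}
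(1+t)\partial_{x_i}B=\int_0^t\!\!\int\big(\chi(s,\widetilde\Z(s))-\chi(s,\bar\X(s),v)\big)\,dv\,ds+O(\mathcal R).
\end{equation}

For fixed $s<t$, let $\Theta(v)=(x-\widetilde\X(s))/\ell$. This is the mean of $\widetilde\V$ over $[s,t]$. The variational equation gives $|\nabla_v\widetilde\X(\tau)|\lesssim t-\tau$, and then
\[
|\nabla\Theta-\mathrm{Id}|+|\widetilde\V(s)-\Theta(v)|\lesssim\N\int_s^t(1+\tau)w(\tau,\bar\X(\tau))\,d\tau\lesssim\min\Big(\eps_1,\frac{\N\kappa(s)}{1+s}\Big).
\]
So $\Theta$ is a diffeomorphism of $\R^3$. By \eqref{c1}, $(1+\ell)|\Theta(v)-v|\lesssim1$. Hence $w(s,\bar\X(s))$ and $\kappa(s)$ change by bounded factors when $v$ is replaced by $\Theta(v)$.

In the first term of \eqref{Bd}, take $\Theta(v)$ as the new variable. The spatial arguments of the two terms then coincide. Since $|\chi|+|\nabla_v\chi|\lesssim\N(1+s)e^{-c|v|^2}w$, the integral in \eqref{Bd} is $O(\mathcal R)$. Now use $\kappa(s)\le\kappa(0)$ and \eqref{i1}--\eqref{i3}, noting that $2p-2>3$:
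\[
|\nabla B|\lesssim\frac{\mathcal R}{1+t}\lesssim\frac{\N^2}R\int e^{-c|v|^2}|v|^{-1}m^{2-2p}\,dv\lesssim\N^2R^{-3}r^{-1}\le\N^2R^{-p}r^{-1-4\delta}.
\]
This completes the proof of \eqref{KS}.
\end{proof}

\subsection{A Liouville Theorem for the Linearized System}
Let $\Z_*(\tau;x,v)=(\X_*,\V_*)$ be the autonomous flow of $\frac12|v|^2+\Phi(x)$. It preserves $F_*$ and Lebesgue measure. For $U=(\E,\upsilon)$, set
\[
\|U\|_{\mathcal Y}=\sup_x\jb x^q(|\E|+|\nabla\E|)+|\upsilon|.
\]
A \emph{linear solution} on $(-\infty,0]$, or on $\R$, is a possibly complex-valued $U(t)$ with $\E,\nabla\E,\upsilon$ continuous and $\sup_t\|U(t)\|_{\mathcal Y}<\infty$, such that
\begin{equation}\label{lin}
\left\{\begin{aligned}
&f(t,x,v)=\int_0^\infty g\big(t-\ell,\Z_*(-\ell;x,v)\big)\,d\ell,\qquad g=F_*\,(v\cdot\E-\upsilon\cdot\nabla\Phi),\\
&\E=-\nabla\phi,\qquad\phi=W*\rho,\qquad\rho=\int f\,dv,\qquad M\dot\upsilon=Q\E(t,0).
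\end{aligned}\right.
\end{equation}
Lemma~\ref{point} and \eqref{I1} apply here with $E=0$, $\xi=0$ and $\varpi=\jb x^{-q}$. They hold for all real $s\le t$, because the flow is autonomous. By \eqref{lag}, the integrals in \eqref{lin} converge absolutely, and $\int\jb v|f|\,dv$ is bounded.

\begin{proposition}\label{liou}
Every linear solution on $(-\infty,0]$ vanishes.
\end{proposition}
\begin{proof}
\emph{Step 1. Localization and compactness.} Suppose that $\sup_t\|U(t)\|_{\mathcal Y}\le1$. As in \eqref{dec}, we have $\rho=\mathcal L\E+S$, where the time integrals now start at $-\infty$ and $S=\iint I\,dv\,ds$. By \eqref{I1} and \eqref{i5},
\begin{equation}\label{Slin}
|S|+[S]_\alpha\lesssim r^{-2+4\alpha}.
\end{equation}
Moreover $\dot\Delta_j\mathcal L\E=-(\dot\Delta_j\mathcal K)*_{(t,x)}\rho$. The frequency-localized kernels are integrable, so Lemma~\ref{kernel} gives $\dot\Delta_j(\rho-S-\G*_{(t,x)}S)=0$ for every $j$. For fixed $t$, the function in parentheses is bounded and tends to zero as $|x|\to\infty$. For $\rho$ this follows from \eqref{lag} and dominated convergence, and for the other terms from \eqref{Slin} and \eqref{conv}. Hence this function vanishes. Using \eqref{conv} and Lemma~\ref{field}, we conclude that
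\begin{equation}\label{loc}
|\rho|+|\phi|+|\E|+|\nabla\E|+[\nabla\E]_\alpha\lesssim r^{-7/4}.
\end{equation}

The equation $\partial_t\rho+\nabla\cdot j=\upsilon\cdot\nabla n$ holds in the sense of distributions, and $j$ is bounded. Hence $\partial_t\phi$ is bounded, and so is $\dot\upsilon$. Since $7/4>q$, the Arzel\`a--Ascoli theorem shows that a bounded sequence of linear solutions has a subsequence converging in $\mathcal Y$, locally uniformly in time. The limit is a linear solution, by dominated convergence.

We record two facts for later use. Let $(\cdot,\cdot)_*$ and $\|\cdot\|_*$ denote the inner product and norm of $L^2(F_*^{-1}dx\,dv)$. The flow defines a unitary group on this space, with skew-adjoint generator $\mathcal T=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v$, and $\|g(t)\|_*<\infty$ by \eqref{loc}. Also, from $\nabla\Phi=Q\nabla W+W*\nabla n$,
\begin{equation}\label{force}
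\int\rho\nabla\Phi\,dx=Q\E(t,0)+\int\phi\nabla n\,dx=M\dot\upsilon+\int\phi\nabla n\,dx.
\end{equation}

\medskip
\emph{Step 2. There is no time-harmonic solution.} Suppose that $e^{i\omega t}(\E(x),\upsilon)$ is a linear solution, with $\omega\in\R$. In this step $f,\rho,\phi,g$ denote the values at $t=0$. For $\eta>0$ let $\zeta=\eta+i\omega$, and put
\[
f_\eta=\int_0^\infty e^{-\zeta\ell}g\circ\Z_*(-\ell)\,d\ell=(\zeta+\mathcal T)^{-1}g,\qquad\rho_\eta=\int f_\eta\,dv.
\]
As $\eta\to0$, $\rho_\eta\to\rho$ pointwise and boundedly. We claim that $\rho_\eta$ is also bounded in $L^2$. Decompose it as in Step 1, with the source $e^{\zeta s}(\E,\upsilon)$ for $s\le0$. The part $S$ obeys \eqref{Slin} uniformly in $\eta$. The other part is obtained from $\phi\in L^2$ by the Fourier multiplier $-\int_0^\infty e^{-\zeta\ell}\ell|k|^2e^{-\ell^2|k|^2/2}d\ell$, which has modulus at most $1$. This proves the claim, so $\rho_\eta\rightharpoonup\rho$ in $L^2$.

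Since $g=-\mathcal T(F_*\phi)-F_*\upsilon\cdot\nabla\Phi$ and $\mathcal Tf_\eta=g-\zeta f_\eta$,
\[
\eta\|f_\eta\|_*^2=\operatorname{Re}(f_\eta,g)_*
=\operatorname{Re}\Big(\upsilon\cdot\int\bar\phi\nabla n-\zeta\int\rho_\eta\bar\phi-\bar\upsilon\cdot\int\rho_\eta\nabla\Phi\Big).
\]
Let $\eta\to0$ and use \eqref{force}. The two terms containing $\nabla n$ have opposite real parts. The remaining terms, $-i\omega\int\rho\bar\phi$ and $-i\omega M|\upsilon|^2$, are purely imaginary. Therefore
\begin{equation}\label{flux}
\eta\|f_\eta\|_*^2\to0.
\end{equation}

Along every orbit, Lemma~\ref{Phi} gives $\frac d{d\tau}(\X_*\cdot\V_*)\ge|\V_*|^2+\Phi\ge\frac12|v|^2+\Phi(x)>0$. So each orbit crosses $\Sigma=\{x\ne0,\ x\cdot v=0\}$ exactly once, and transversally. Lebesgue measure is thus the product of $d\tau$ and a smooth positive measure $d\Sigma$. For $z=(x,v)\in\Sigma$ we also get
\begin{equation}\label{peri}
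|\X_*(\tau;z)|^2\ge|x|^2+\tfrac12|v|^2\tau^2+\Phi(x)\tau^2.
\end{equation}
Hence the function
\[
\mathcal A(z)=\int_\R e^{i\omega s}g(\Z_*(s;z))\,ds
\]
is well defined and continuous on $\Sigma$. We have $f_\eta(\Z_*(\tau;z))=e^{-\zeta\tau}\int_{-\infty}^\tau e^{\zeta s}g(\Z_*(s;z))\,ds$. Keep only $\tau>0$, substitute $\tau=\tau'/\eta$, and apply Fatou's lemma. This gives
\[
\liminf_{\eta\to0}\eta\|f_\eta\|_*^2\ge\frac12\int_\Sigma|\mathcal A|^2F_*^{-1}\,d\Sigma.
\]
By \eqref{flux}, $\mathcal A\equiv0$. Now $F_*$ is constant on orbits, and $\V_*\cdot\E(\X_*)=-\frac d{ds}\phi(\X_*)$. Integrating by parts, we obtain
\[
\int_\R e^{i\omega s}\psi(\X_*(s;z))\,ds=0\quad(z\in\Sigma),\qquad\text{where }\psi=i\omega\phi-\upsilon\cdot\nabla\Phi.
\]

Fix $x\ne0$ and a unit vector $\theta\perp x$. Take $z=(x,a\theta)$, substitute $s=s'/a$, and let $a\to\infty$. Then $\X_*(s'/a;z)\to x+s'\theta$. By \eqref{peri} and \eqref{loc} we may pass to the limit, and we find $\int\psi(x+s'\theta)\,ds'=0$. So $\psi$ has zero integral over every line that misses the origin. Averaging over the lines through a given point shows that $|x|^{-2}*\psi=0$ almost everywhere. Since $\psi\in L^1+L^2$, on which this Riesz potential is injective, $\psi=0$.

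The function $\phi$ is bounded, whereas $\upsilon\cdot\nabla\Phi$ is unbounded unless $\upsilon=0$. Hence $\upsilon=0$ and $\omega\phi=0$. If $\omega=0$, then \eqref{lin} gives $f=-F_*\phi$. Thus $(I-\Delta+n)\phi=0$ with $\phi\in H^1$, and again $\phi=0$.

\medskip
\emph{Step 3. There is no solution on $\R$.} We use a classical argument of Beurling. Let $U\ne0$ be a linear solution on $\R$, and let $\omega$ belong to the support of its Fourier transform in time. Choose Schwartz functions $\chi_N$, with Fourier support in $(\omega-1/N,\omega+1/N)$, such that $U_N=\chi_N*_tU\ne0$. Each $U_N$ is a linear solution. After scaling and translating in time, we may assume that $\sup_t\|U_N(t)\|_{\mathcal Y}=1$ and $\|U_N(0)\|_{\mathcal Y}\ge1/2$. Bernstein's inequality gives $\|(\partial_t-i\omega)U_N\|_{\mathcal Y}\lesssim1/N$. By Step 1, a subsequence converges to a nonzero time-harmonic solution. This contradicts Step 2.

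\medskip
\emph{Step 4. Conclusion.} There is $T_1>0$ such that every linear solution on $(-\infty,0]$ satisfies
\[
\sup_{t\le-T_1}\|U(t)\|_{\mathcal Y}\le\tfrac12\sup_{t\le0}\|U(t)\|_{\mathcal Y}.
\]
Otherwise there are solutions $U_N$ of supremum $1$ and times $t_N\to-\infty$ with $\|U_N(t_N)\|_{\mathcal Y}\ge1/2$. A subsequence of $U_N(t_N+\cdot)$ would converge to a nonzero solution on $\R$, contradicting Step 3.

By iteration, $U$ decays exponentially as $t\to-\infty$. By \eqref{loc}, so do $\|g(t)\|_*$, $\|f(t)\|_*$ and $\|\rho(t)\|_{L^2}$. We may assume that $U$ is real. Then $j\in L^2$, and
\[
\frac12\frac d{dt}\|f\|_*^2=\int j\cdot\E-\upsilon\cdot\int\rho\nabla\Phi,\qquad
\frac12\frac d{dt}\int\rho\phi=-\int j\cdot\E+\upsilon\cdot\int\phi\nabla n.
\]
By \eqref{force}, the energy $\|f\|_*^2+\int\rho\phi+M|\upsilon|^2$ is constant. Its three terms are nonnegative and tend to zero as $t\to-\infty$. Hence $U=0$.
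\end{proof}

\section{Closure of the Bootstrap and Proof of Theorem~\ref{main}}\label{s5}
\noindent\textbf{Proof of Theorem~\ref{main}.}
We claim that there are $\eps_2\in(0,\eps_1/2]$ and $C_*$ such that every strong solution on any interval $[0,T]$ satisfies
\begin{equation}\label{close}
\N_T\le\eps_2\quad\Longrightarrow\quad\N_T\le C_*\eps.
\end{equation}
Suppose not. Then there are solutions on intervals $[0,T^{(i)}]$ with norms $\N^{(i)}\to0$ and data of size $\eps^{(i)}$, where $\eps^{(i)}/\N^{(i)}\to0$.

\medskip
\emph{Step 1. The norm is attained near the charge and at late times.} By Proposition~\ref{key}, there is a fixed ball $B_0$ outside of which $|E^{(i)}|+|\nabla E^{(i)}|\le\frac12\N^{(i)}w$. Hence there are times $t_i\le T^{(i)}$ such that
\begin{equation}\label{nontriv}
\|E^{(i)}(t_i)\|_{C^1(B_0)}+|u^{(i)}(t_i)|\ge c\,a_i,\qquad a_i:=\N^{(i)}\jb{t_i}^{-p}.
\end{equation}
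Since $\eps^{(i)}/\N^{(i)}\to0$, Proposition~\ref{finite} forces $t_i\to\infty$.

\medskip
\emph{Step 2. Passage to the limit.} Put
\[
(\E_i,\upsilon_i,\phi_i,\rho_i)(t)=a_i^{-1}(E^{(i)},u^{(i)},\phi^{(i)},\rho^{(i)})(t_i+t).
\]
For $-2t_i/3\le t\le0$, the norms $\|(\E_i,\upsilon_i)(t)\|_{\mathcal Y}$ are uniformly bounded. By Proposition~\ref{key} and Lemma~\ref{rough}, $\phi_i(t)$ is bounded in $C^{2,\alpha}$. By \eqref{cont} and Lemma~\ref{rough}, $\partial_t\phi_i$ is bounded, and so is $\dot\upsilon_i$. Along a subsequence, $(\E_i,\nabla\E_i,\upsilon_i)$ therefore converges locally uniformly on $(-\infty,0]\times\R^3$. The limit $U=(\E,\upsilon)$ is bounded in $\mathcal Y$, and $U(0)\ne0$ by \eqref{nontriv}. Since $\xi^{(i)}\to0$ uniformly, $M\dot\upsilon=Q\E(t,0)$.

Fix $t\le0$, and compute $\rho_i(t)$ from \eqref{duh}. By Lemma~\ref{rough}, the data and the times $s\le(t_i+t)/2$ contribute $O(t_i^{-\delta/2})$. For the remaining times, \eqref{p1} bounds the integrand by
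\[
C(1+\ell)^\nu e^{-c|v|^2}\jb{x-\ell v}^{-q},
\]
which is integrable in $(\ell,v)$ by \eqref{lag}. For fixed $x\ne0$, $v$ and $\ell$, the characteristics converge to $\Z_*(-\ell;x,v)$, because $E^{(i)}$ and $\xi^{(i)}$ tend to zero uniformly. So $\rho_i(t)$ converges almost everywhere and boundedly to the density defined by \eqref{lin}. Thus $U$ is a nonzero linear solution on $(-\infty,0]$. This contradicts Proposition~\ref{liou} and proves \eqref{close}.

\medskip
\emph{Step 3. Continuation.} Choose $\eps_0$ so that $C_*\eps_0\le\eps_2/2$, and so that $\eps\le\eps_0$ implies $\N_0\le\eps_2/2$. By \eqref{close} and the continuity of $\N_T$, any strong solution satisfies $\N_T\le C_*\eps$ as long as it exists. Proposition~\ref{lwp} gives global existence and uniqueness. The bound on $\N$ is \eqref{m1} together with the bound on $\dot\xi$, and Lemma~\ref{rough} completes \eqref{m2}. The last assertion of the theorem follows by integrating $\dot\xi$, since $n$ is Lipschitz. \hfill$\Box$

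\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}.}
(i) Let $(x,v)$ range over a compact subset of $\{v\ne0\}$, and let $t'\ge t$ with $t$ large. Within distance $1$ of the line $x+\tau v$, the total force is $O(\tau^{-p-q})$ for $\tau\ge t$. By a continuity argument, the characteristic through $(t',x+t'v,v)$ satisfies
\[
|\X(t)-(x+tv)|+t|\V(t)-v|\lesssim t^{2-p-q}.
\]
Now $F(t,\cdot)=F(0,\cdot)\circ\Z(0;t,\cdot)$, and $F(0,\cdot)$ is Lipschitz. By \eqref{v1},
\[
|F(t',x+t'v,v)-F(t,x+tv,v)|\lesssim t^{1+\nu}t^{2-p-q}\le t^{-1+4\delta}.
\]
The Cauchy criterion gives (i).

(ii) By \eqref{cont}, $\int\rho\,dx$ is constant. Put $K=t^{1+4\delta}$, and integrate \eqref{p1} over $|x|\ge K$. If $|v|\le K/(2t)$, then $|\bar\X(s)|\ge K/2$. Larger velocities are controlled by the Gaussian. We obtain
\[
\int_{|x|\ge K}|\rho|\,dx\lesssim t^{1+\nu}K^{-1+3\delta}+t^2e^{-ct^{8\delta}}\to0,
\]
because $(1+4\delta)(1-3\delta)>1$. Hence $|\iint f_{\rm in}|\lesssim K^3\|\rho(t)\|_{L^\infty}$ for large $t$. \hfill$\Box$

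\section{Appendix}\label{s6}
\noindent\textbf{Proof of Lemma~\ref{Phi}.}
Let $W_2=e^{-\sqrt2|x|}/(4\pi|x|)$, the kernel of $(2-\Delta)^{-1}$. Starting from $\Phi_0=0$, define
\[
\Phi_{i+1}=QW_2+W_2*(\Phi_i-1+e^{-\Phi_i}).
\]
For $a\ge0$, the function $a-1+e^{-a}$ is increasing and lies between $0$ and $a$. Also $W=W_2+W_2*W$. So the sequence increases to a radial solution of \eqref{eq} with $QW_2\le\Phi\le QW$.

As a function of $\varrho=|x|>0$, $Y=\varrho\Phi$ solves $Y''=Y+\varrho(1-e^{-\Phi})$. Thus $Y\le Y''\le2Y$. Since $Y$ is convex and tends to zero, $Y'\le0$ and $Y'\to0$. Multiplying by $Y'$ and integrating to infinity, we get $Y\le-Y'\le\sqrt2Y$. Hence
\[
(1+1/\varrho)\Phi\le-\Phi'\le(\sqrt2+1/\varrho)\Phi.
\]
Finally $\Phi''=Y''/\varrho-2\Phi'/\varrho$ and $1/\varrho\lesssim1+\Phi$. The stated bounds follow. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Lemma~\ref{field}.}
Fix $x$. Replacing $\rho$ by $\rho-\rho(x)$ does not change $E$. Summing increments of length at most $1$ gives $|\rho(x+y)-\rho(x)|\lesssim\jb y^C\omega(x)$. Hence $\phi=W*(\rho-\rho(x))$ is $O(\omega(x))$ on $B(x,3)$. On this ball, $(I-\Delta)\phi$ has $C^\beta$ norm $O(\omega(x))$. The interior Schauder estimate concludes the proof. \hfill$\Box$

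\medskip
\noindent\textbf{Proof of Lemma~\ref{int}.}
We have $\jb{\bar\X(s)}\ge m-s|v|$ and $\int_\R\jb{\bar\X(s)}^{-q}ds\lesssim1/|v|$. The times $s\le m/(2|v|)$ therefore contribute $O(m^{1-p-q})$ to the first integral in \eqref{i1}, and the others contribute $O(|v|^{p-1}m^{-p})$. If $m\ge4r$ and $s\le t/2$, then $|\bar\X(s)|\ge(|x-tv|-|x|)/2\gtrsim m$. This gives the second bound.

For \eqref{i2}, use $R\lesssim(1+t)\jb v+|\bar\X(s)|$ and $m\le\jb{\bar\X(s)}+s|v|$ to obtain
\[
\frac{1+s}{\jb{s,\bar\X(s)}}\lesssim\frac{(1+t)\jb v}R,\qquad\jb{s,\bar\X(s)}\gtrsim\frac m{\jb v}.
\]
Thus $(1+s)^2w\lesssim(1+t)R^{-1}\jb v^2m^{2-p}\jb{\bar\X(s)}^{-q}$, and we integrate in $s$.

The bound \eqref{i3} is clear for $t\le1$. For $t\ge\max(1,r)$, the substitution $x_0=x-tv$ bounds the integral by
\[
t^{j-3}\int\jb{x_0}^{-a}|x-x_0|^{-j}\,dx_0\lesssim t^{j-3}r^{-j}.
\]
For $1\le t\le r$, the region $m\ge r/2$ contributes $O(r^{-a})$. In the region $m\le r/2$ we have $t|v|\ge r/2$, and the same substitution gives $O(t^{j-3}r^{-j}e^{-cr^2/t^2})=O(r^{-3})$.

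Finally, $d_\infty$ depends only on $x$ and $\theta=v/|v|$. If $\vartheta$ is the angle between them, then $d_\infty=|x|\sin\vartheta$ for $\vartheta\le\pi/2$, and $d_\infty=|x|$ otherwise. Hence
\[
\int_{\mathbb S^2}e^{-cd_\infty}\,d\theta\lesssim r^{-2}.
\]
For fixed $\theta$, the condition $m\le K$ confines $t|v|$ to an interval of length at most $2K$ contained in $[0,r+K]$. This gives \eqref{i4}. For \eqref{i5}, use polar coordinates in $v$ and substitute $a=\ell|v|$. Then $1+\ell\lesssim(1+|v|^{-1})\,r\jb{x-a\theta}$, and the integral in $a$ converges uniformly because $q-4\alpha>1$. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Lemma~\ref{kernel}.}
For $\operatorname{Im}z\le0$, let $P(z)=\int_0^\infty e^{-iz\theta}\theta e^{-\theta^2/2}\,d\theta$. Integration by parts gives $|P^{(N)}(z)|\lesssim_N\jb z^{-2-N}$. For real $z$ we have $\operatorname{Im}P(z)=-\sqrt{\pi/2}\,ze^{-z^2/2}$, and $P(0)=1$. So the boundary curve of $P$ avoids $(-\infty,0)$. By the argument principle, $P$ omits this half-line, and therefore $|1+\beta P|\ge c$ for $0\le\beta\le1$.

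Let $\Gamma_\beta$ be the inverse Fourier transform of $P/(1+\beta P)$. It vanishes for $\theta<0$. The bounds on $P^{(N)}$ show that every $(\theta\partial_\theta)^N\partial_\beta^{N'}\Gamma_\beta$ is bounded and rapidly decreasing. The resolvent is given by
\[
\widehat\G(t,k)=-|k|\jb k^{-2}\,\Gamma_{\jb k^{-2}}(t|k|).
\]
Its derivatives of order $N$ in $k$ are $O(|k|^{1-N}\jb k^{-2}\jb{tk}^{-5})$, and the same is true of $\widehat{\mathcal K}$. Hence
\[
|\dot\Delta_j\G|+|\dot\Delta_j\mathcal K|\lesssim2^{4j}\jb{2^j}^{-2}\big(1+2^j(t+|x|)\big)^{-5}.
\]
Each piece is integrable, and summing over $j$ gives the pointwise bound.

To prove \eqref{conv}, divide the support of $\G$ into the unit ball and dyadic shells of radius $K\ge1$ in $\R^4$. The kernel is integrable on the unit ball. On each shell it is $O(K^{-4})$, so the shell contributes at most a constant times the average of the weight over a ball of radius $2K$ centered at $(t,x)$. This average is
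\[
O(R^{-a}r^{-a'})\ \text{ for }K\le r/8,\qquad O(R^{-a}K^{-a'})\ \text{ for }r/8\le K\le R/8,\qquad O(K^{-a-a'})\ \text{ for }K\ge R/8.
\]
Summing over $K$ gives \eqref{conv}. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Proposition~\ref{lwp}.}
The bound $\N_0\lesssim\eps$ follows from Lemma~\ref{field}. Let $E^0,E^1$ satisfy \eqref{BA} with $T\le T_0$. We claim that
\begin{equation}\label{contr}
\|\mathscr F[E^1](t)-\mathscr F[E^0](t)\|_\infty\le C(T_0)\,\mathfrak d(t),\qquad\mathfrak d(t)=\int_0^t\|E^1-E^0\|_\infty\,ds.
\end{equation}
The corresponding positions of the charge satisfy
\[
|\xi^1-\xi^0|+|\dot\xi^1-\dot\xi^0|+\int_0^t|\ddot\xi^1-\ddot\xi^0|\,ds\le C(T_0)\,\mathfrak d(t).
\]
The linear interpolants $(E^\theta,\xi^\theta)$, $0\le\theta\le1$, satisfy \eqref{H}. Fix $x$ outside the segment $[\xi^0(t),\xi^1(t)]$. Then $\partial_\theta(\X-\xi^\theta)$ solves \eqref{J} with a forcing term. Its final data, and the $L^1$ norm in time of the forcing, are at most $C(T_0)\mathfrak d(t)$. Duhamel's formula and \eqref{v1} give $|\partial_\theta\Z(0)|\le C(T_0)e^{C\lambda}\mathfrak d(t)$. Now
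\[
f=F(0,\Z(0))-F_*(x-\xi^\theta(t),v),\qquad|\nabla F(0,\cdot)|\lesssim F_*^{1/2}.
\]
Hence $|\partial_\theta f|\le C(T_0)e^{-c|v|^2}\mathfrak d(t)$. Since $\nabla W\in L^1$, \eqref{contr} follows. Gronwall's inequality then gives uniqueness.

For existence, extend the given field to $[0,T+\tau]$ by its value at time $T$, and iterate $\mathscr F$. All iterates agree with the given field on $[0,T]$. By \eqref{f2} and induction, they satisfy $\N_{T+\tau}\le\eps_1$, provided that $\tau$ is small in terms of an upper bound for $T$. By \eqref{contr} they converge uniformly. By \eqref{f2} the limit belongs to $C([0,T+\tau];\B)$. It is a fixed point of $\mathscr F$, and hence the field of a strong solution. \hfill$\Box$

\end{document}
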